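# A short proof of the prime and polynomial distance theorems for colourings of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davies, McCarty and Pilipczuk proved that every finite colouring of the plane has a monochromatic pair of points at prime distance, and likewise for distances given by an integer polynomial. We give one short proof of both theorems. It uses invariant means, the Cauchy–Schwarz inequality, and the identity $|u-\rho|=|\rho u-1|$ for $|u|=1$ and real $\rho$. It needs no analytic number theory, Fourier analysis or ergodic structure theory. The proof shows more: in every finite colouring of the plane, measurable or not, one colour class realises all sufficiently large distances.

## 1. Introduction

Our aim is a simple proof of the following theorem.

**Theorem A** (Davies, McCarty and Pilipczuk [5, Theorems 1.1 and 1.2]). *Let the plane be coloured with finitely many colours.*

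1. *If $f$ is a non-constant polynomial with integer coefficients and positive leading coefficient, then two distinct points of the same colour are at distance $f(n)$ for some integer $n$.*
2. *Two points of the same colour are at prime distance.*

### Previous work

Davies [3] proved the case of odd distances. The proof in [5] extends his method. It embeds specially constructed Cayley graphs of $\mathbb Z^2$ in the plane and applies a spectral ratio bound. The spectrum is estimated by the circle method, separately for polynomials and for primes, using Vinogradov's exponential sum estimates and the prime number theorem with an error term.

For *measurable* colourings, Furstenberg, Katznelson and Weiss [8] showed that all large distances occur monochromatically; see also [1, 7]. For arbitrary colourings of $\mathbb R^4$, Davies [4] recently obtained all large distances with rational square.

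A second route to Theorem A comes from OpenAI's rigidity theorem [12, Theorem 2.3], which we quote from [9, 10]. It concerns rotation-invariant probability measures on the dual of the discrete group $\overline{\mathbb Q}\subset\mathbb C$: if such a measure gives no mass to the Euclidean-continuous characters, then it is Haar measure. A routine spectral argument then gives all large *algebraic* distances, so we regard that case as known. However, the proof of the rigidity theorem uses a Furstenberg–Zimmer tower, transfinite induction and conditional multiple averages (see the account in [13, §8.3.4]).

### What is new

We give a short direct proof of the following statement, using none of the results above.

**Theorem B.** *For every finite colouring of the plane there are a colour class $A$ and a number $r_0>0$ such that every real $r\ge r_0$ is the distance between two points of $A$.*

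Theorem A follows at once, because $f(n)\to\infty$ as $n\to\infty$ and there are infinitely many primes.

The main contribution is the proof, whose only outside input is the existence of invariant means. To our knowledge, Theorem B for arbitrary real distances is also new. It disproves a conjecture of Bukh (Section 4).

### The idea

We show that the centred autocorrelation $\psi(r)$ of a colour class tends to $0$. To do this, we average $\psi(P(u))$ over $|u|=1$, where $P$ is a complex polynomial.

* By differencing, this average is small for a typical value of the leading coefficient of $P$, whatever the other coefficients are.
* If $|\psi(r)|$ is large, the average is large for some polynomial with leading coefficient of modulus $r$ and a prescribed zero $\rho$ near $1$. Moving this zero to $1/\rho$ preserves $|P|$ on the circle and multiplies the leading coefficient by $\rho$.

So a large value of $|\psi(r)|$ makes a whole annulus of leading coefficients atypical. This cannot happen for arbitrarily large $r$.

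Several ingredients are borrowed. Radial positive definite autocorrelations are standard in the measurable setting [11]. The differencing is that of Weyl and van der Corput. Averaging an arbitrary colouring over rotations, followed by van der Corput's method, also occurs in [12]. Reflecting a zero in the unit circle is the classical device from the Fejér–Riesz factorisation. The step that we believe is new is Lemma 3.

## 2. Means and positive definite functions

A *mean* on a set $G$ is a linear functional $m$ on the space of **all** bounded functions $h:G\to\mathbb R$ such that $\inf h\le m(h)\le\sup h$. A mean is monotone. It also satisfies $m(h)^2\le m(h^2)$, since $m\big((h-m(h))^2\big)\ge0$.

If $G$ is a commutative semigroup, $m$ is *invariant* if $m(h(\cdot+y))=m(h)$ for all $h$ and all $y\in G$. We use the following classical fact [6].

> Every commutative semigroup has an invariant mean.

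This is the Markov–Kakutani fixed point theorem, applied to the translations acting on the weak-$*$ compact convex set of means.

Let $G$ be an abelian group. An even function $\varphi:G\to\mathbb R$ is *positive definite* if $\sum_{i,j}p_ip_j\varphi(x_i-x_j)\ge0$ for all finite lists of points $x_i\in G$ and weights $p_i\in\mathbb R$. The next lemma is standard.

**Lemma 1.** *Let $\varphi$ be positive definite, with $\varphi(0)\le1$.*

*(a) For all points $x_i$ and real weights $p_i$,*
$$\Big(\sum_i p_i\varphi(x_i)\Big)^2\le\sum_{i,j}p_ip_j\varphi(x_i-x_j).$$
*In particular, $|\varphi|\le1$.*

*(b) Let $\delta\ge 0$ be the infimum of the right-hand side over all points and real weights with $\sum_i p_i=1$. Then $\varphi-\delta$ is positive definite, and $m(\varphi)=\delta$ for every invariant mean $m$.*

*Proof.* (a) The form $\langle p,q\rangle=\sum_{x,y}p(x)q(y)\varphi(x-y)$ on finitely supported real functions is positive semidefinite. Apply the Cauchy–Schwarz inequality to $\sum_i p_i1_{\{x_i\}}$ and $1_{\{0\}}$.

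(b) By scaling, $\sum_{i,j} p_ip_j\varphi(x_i-x_j)\ge\delta(\sum_i p_i)^2$ for all real weights. So $\psi=\varphi-\delta$ is positive definite, and $\psi(0)\le1$.

Given $\varepsilon>0$, choose points and weights with $\sum_i p_i=1$ and $\sum_{i,j} p_ip_j\psi(x_i-x_j)\le\varepsilon^2$. Part (a), applied to $\psi$ and the points $x+x_i$, gives $|\sum_i p_i\psi(x+x_i)|\le\varepsilon$ for every $x$. Taking the mean over $x$ gives $|m(\psi)|\le\varepsilon$. Hence $m(\psi)=0$. ∎

## 3. Proof of Theorem B

Identify the plane with $\mathbb C$, and let $\mathbb T=\{u\in\mathbb C:|u|=1\}$. Fix invariant means $\mathbb E_x$ on $(\mathbb C,+)$ and $\mathbb E_u$ on $(\mathbb T,\times)$; the subscript names the variable being averaged. No measurability is needed, and we never interchange two means. A function on $\mathbb C$ is *radial* if it depends only on $|z|$.

### Step 1. The autocorrelation

There are finitely many colours, so some colour class $A$ has $\alpha:=\mathbb E_x1_A(x)>0$. Put
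$$\varphi(z)=\mathbb E_u\,\mathbb E_x\,1_A(x)\,1_A(x+uz).$$
If $\varphi(r)>0$ for some $r>0$, then $A$ contains two points at distance $r$.

The invariance of $\mathbb E_u$ shows that $\varphi$ is radial. The invariance of $\mathbb E_x$ gives
$$\sum_{i,j}p_ip_j\varphi(z_i-z_j)=\mathbb E_u\,\mathbb E_x\Big(\sum_ip_i1_A(x+uz_i)\Big)^2\ge\alpha^2\Big(\sum_ip_i\Big)^2.$$
By Lemma 1 we can therefore write $\varphi=\delta+\psi$, where $\delta\ge\alpha^2>0$ and

> $\psi$ is radial and positive definite, $|\psi|\le1$, and $m(\psi)=0$ for every invariant mean $m$ on $\mathbb C$.

**It suffices to prove that $\psi(r)\to0$ as $r\to\infty$.**

For a polynomial $P\in\mathbb C[u]$, define
$$M(P)=\mathbb E_u\,\psi(P(u)).$$
We use two properties of $M$.

**(M1)** If there is $v\in\mathbb T$ with $|Q(u)|=|P(vu)|$ for all $u\in\mathbb T$, then $M(Q)=M(P)$.

**(M2)** If $M(P_1)=\dots=M(P_n)=\beta$, then
$$\beta^2\le\frac1n+\frac1{n^2}\sum_{i\ne j}M(P_i-P_j).$$

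Property (M1) holds because $\psi$ is radial and $\mathbb E_u$ is invariant. For (M2), note that $M$ is positive definite on the additive group $\mathbb C[u]$, being a mean of the positive definite functions $P\mapsto\psi(P(u))$. Also $M(0)\le1$. Now apply Lemma 1(a) with $p_i=1/n$.

For an integer $d\ge0$ and $z\in\mathbb C$, define
$$g_d(z)=\sup\big\{M(P):\ P(u)=zu^d+\text{terms of degree less than }d\big\}.$$
Then $|g_d|\le1$ and $g_0=\psi$. The function $g_d$ is radial, since multiplying $P$ by a constant of modulus $1$ does not change $M(P)$.

### Step 2. Differencing

**Lemma 2.** *For every $d\ge0$ and every invariant mean $m$ on $\mathbb C$, we have $m(g_d)=0$.*

*Proof.* We use induction on $d$. The case $d=0$ holds by Step 1. Let $d\ge1$ and $n\ge1$, and choose $v_1,\dots,v_n\in\mathbb T$ with distinct $d$th powers.

Given $P(u)=zu^d+\cdots$, put $P_i(u)=P(v_iu)$. Then $M(P_i)=M(P)$ by (M1). The $P_i$ all have the same constant term, so
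$$P_i(u)-P_j(u)=u\,\big((v_i^d-v_j^d)\,z\,u^{d-1}+\text{terms of degree less than }d-1\big).$$
The factor $u$ does not affect $M$, so (M2) gives
$$M(P)^2\le\frac1n+\frac1{n^2}\sum_{i\ne j}g_{d-1}\big((v_i^d-v_j^d)z\big).$$
The right-hand side depends on $P$ only through $z$. It is therefore also an upper bound for $g_d(z)^2$.

Now apply $m$ in the variable $z$. For $\lambda\ne0$, the functional $h\mapsto m(h(\lambda\,\cdot))$ is again an invariant mean on $\mathbb C$. By the induction hypothesis, each term of the sum has mean $0$. Thus
$$m(g_d)^2\le m(g_d^2)\le\frac1n.$$
Since $n$ is arbitrary, $m(g_d)=0$. ∎

### Step 3. Reflecting a zero

**Lemma 3.** *If $d\ge1$ and $0<r\le|z|\le2^{1/d}r$, then*
$$\psi(r)^4\le\frac1d+\Big(1-\frac1d\Big)g_d(z).$$

*Proof.* Let $h(u)=\psi(r(u-1))$ for $u\in\mathbb T$, and put $\beta=\mathbb E_uh(u)=M(r(u-1))$. For points $u_i\in\mathbb T$ and real weights $p_i$, radiality and Lemma 1(a) give
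$$\sum_{i,j}p_ip_j\,h(u_i/u_j)=\sum_{i,j}p_ip_j\,\psi(ru_i-ru_j)\ge\psi(r)^2\Big(\sum_ip_i\Big)^2.$$
So $h$ is positive definite on the group $\mathbb T$, and Lemma 1(b) gives
$$\beta\ge\psi(r)^2.$$

Put $\rho=|z|/r$. For $1\le i\le d$, the numbers $1,\rho^{i-1},\rho^i$ lie in $[1,2]$, so they are the side lengths of a possibly degenerate triangle. Hence there are $s_i,t_i\in\mathbb T$ with $s_i\rho^i-t_i\rho^{i-1}=1$. Define
$$P_i(u)=r\,(s_iu^i-t_iu^{i-1}).$$
Then $P_i(\rho)=r$ for every $i$. On $\mathbb T$ we have $|P_i(u)|=r\,|(s_i/t_i)u-1|$, so $M(P_i)=\beta$ by (M1).

Let $i>j$. The polynomial $P_i-P_j$ has leading term $rs_iu^i$ and vanishes at $\rho$. Write
$$P_i(u)-P_j(u)=(u-\rho)\,S(u),\qquad\text{and put}\qquad Q(u)=u^{d-i}(\rho u-1)\,S(u).$$
For $u\in\mathbb T$ we have $|\rho u-1|=|\rho-\bar u|=|u-\rho|$. So $|Q|=|P_i-P_j|$ on $\mathbb T$. Moreover, $Q$ has degree $d$, and its leading coefficient $\rho rs_i$ has modulus $|z|$. Therefore
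$$M(P_j-P_i)=M(P_i-P_j)=M(Q)\le g_d(z).$$
Applying (M2) to $P_1,\dots,P_d$ now gives
$$\psi(r)^4\le\beta^2\le\frac1d+\Big(1-\frac1d\Big)g_d(z).\qquad∎$$

### Step 4. Conclusion

Suppose that $|\psi(r_n)|\ge\varepsilon>0$ for some sequence of positive reals $r_n\to\infty$. Fix an integer $d>\varepsilon^{-4}$ and a real $\theta$ with $1<\theta<2^{1/d}$.

For each fixed $x\in\mathbb C$ and all large $n$, we have $r_n\le|x+\theta r_n|\le2^{1/d}r_n$. For these $n$, Lemma 3 gives
$$\varepsilon^4\le\frac1d+\Big(1-\frac1d\Big)g_d(x+\theta r_n).\tag{$*$}$$

Let $\mathbb E_n$ be an invariant mean on $(\mathbb N,+)$. By invariance, it ignores any finite number of terms of a sequence. The formula
$$m(h)=\mathbb E_x\,\mathbb E_n\,h(x+\theta r_n)$$
defines a mean on $\mathbb C$, which is invariant because $\mathbb E_x$ is. Apply $\mathbb E_n$ and then $\mathbb E_x$ to $(*)$. By Lemma 2,
$$\varepsilon^4\le\frac1d+\Big(1-\frac1d\Big)m(g_d)=\frac1d.$$
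This contradicts the choice of $d$.

Hence $\psi(r)\to0$, and so $\varphi(r)\to\delta>0$. This proves Theorem B, and with it Theorem A. ∎

## 4. Remarks

**Other sets of distances.** By Theorem B, no finite colouring of the plane avoids an unbounded set of distances. In particular, the questions of Soifer (distances $2^n$) and Kahle (distances $n!$) recorded in [5, Section 5] have negative answers. These two answers can also be deduced from [12].

**Bukh's conjecture.** Bukh [2] conjectured that every algebraically independent set of distances can be avoided by a finite colouring of the plane (we follow the statement in [5, Section 5]). Choose successively real numbers $r_n>n$ with $r_n$ transcendental over the countable field $\mathbb Q(r_1,\dots,r_{n-1})$. The set $\{r_1,r_2,\dots\}$ is algebraically independent and unbounded. By Theorem B it is a counterexample.

**Effectivity.** The existence of invariant means relies on the axiom of choice. Unlike [5], our proof does not exhibit explicit graphs of large chromatic number.
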